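\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Supp}{\operatorname{Supp}}

\begin{document}

\title[Semiprimitivity of group algebras]{Torsion-free groups and semiprimitivity of their group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group algebra $KG$ is semiprimitive whenever $G$ is a torsion-free group and $K$ is a field of characteristic zero. This settles the torsion-free case of the semiprimitivity problem for rational group algebras, which goes back to the 1950s. The main step holds for all groups and all fields: if $KA$ is semiprimitive for every finitely generated amenable subgroup $A$ of $G$, then $KG$ is semiprimitive. Its proof develops the support counting argument by which Alexander and Nishinaka \cite{AN} obtained primitive group algebras.
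\end{abstract}

\maketitle

\section{Introduction}

A ring $R$ is called semiprimitive if its Jacobson radical $J(R)$ is zero, that is, if no non-zero element of $R$ annihilates every irreducible $R$-module. The semiprimitivity problem in characteristic zero asks whether the group algebra $KG$ is semiprimitive for every group $G$ and every field $K$ of characteristic zero. Our aim is to answer this question for all torsion-free groups, and to reduce it to amenable groups in general.

In 1950, Rickart \cite{Ri} showed that $\C G$ is always semiprimitive. In 1959, Amitsur \cite{Am} obtained the same conclusion for every field of characteristic zero which is not algebraic over $\Q$, and so the problem comes down to $\Q G$. Passman \cite{Ps62} proved an analogue of Amitsur's theorem in characteristic $p$ for groups without elements of order $p$. Over the prime fields, progress has been made one class of groups at a time, beginning with the extension theorems of Villamayor \cite{Vi}. We refer to \cite{Ps77} for solvable groups and to \cite{Ps97} for locally finite groups.

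For torsion-free groups, the classical approach is through the unit conjecture: if $KG$ has only trivial units, then it is semiprimitive (see \cite[Chapter 13]{Ps77}). This covers unique product groups, but Gardam \cite{Ga} has shown that the unit conjecture fails in characteristic zero. The Kadison--Kaplansky conjecture for $G$ also implies that $\Q G$ is semiprimitive, as we explain in Section~\ref{TF}, but a counterexample to that conjecture has now been announced as well \cite{OAI}.

Another line of work concerns the stronger property of primitivity. In 1973, Formanek \cite{For} proved it for group algebras of free products other than the infinite dihedral group. Alexander and Nishinaka \cite{AN} extended his result to all countably infinite groups in which every finite set of non-identity elements has three conjugates that are \emph{mutually reduced}, meaning that they multiply as if they lay in different free factors. Their criterion was applied to acylindrically hyperbolic groups by Abbott and Dahmani \cite{AD}. Most recently, Flores \cite{Fl1,Fl2} carried the method to countable groups which have Ozawa's property PHP and a non-abelian free subgroup, including the non-trivial countable linear groups with trivial amenable radical. All of these results concern groups with non-abelian free subgroups.

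The idea of \cite{AN} is the following. Given a non-zero element of an ideal, one adds up several conjugates of it, and then multiplies by a sum of free generators. A graph which records coincidences among products shows that multiplication by the resulting element $Y$ enlarges all supports, so that $1+Y$ cannot be a unit. We keep these two steps, but ask only that coincidences be rare on average. Let $\lambda$ denote the left regular representation of a group $\Gamma$ on $\ell^2(\Gamma)$. The condition we use is Powers' averaging property:

\begin{itemize}
\item[$(\dagger)$] For every finite set $F\subseteq\Gamma\setminus\{1\}$ and every $\eps>0$, there are $n\geq1$ and $t_1,\ldots,t_n\in\Gamma$ such that $\|\sum_{i=1}^n\lambda(t_ift_i^{-1})\|\leq\eps n$ for all $f\in F$.
\end{itemize}

By theorems of Haagerup \cite{Ha} and Kennedy \cite{Ke}, $(\dagger)$ holds exactly when $\Gamma$ is $C^*$-simple, that is, when the reduced $C^*$-algebra $C^*_r(\Gamma)$ is simple. One cannot reach this case just by factoring out the amenable radical, since Le Boudec \cite{LB} has constructed groups, even torsion-free ones, which have trivial amenable radical and are not $C^*$-simple. We overcome this by a second count with conjugates, in which the conjugating elements come from an amenable subgroup that need not be normal. Together, the two counts give the following theorem:

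\begin{theorem}\label{MAIN}
Let $K$ be a field and $G$ a group. If $KA$ is semiprimitive for every finitely generated amenable subgroup $A$ of $G$, then $KG$ is semiprimitive.
\end{theorem}

For torsion-free amenable groups, the Kadison--Kaplansky conjecture is true by the work of Higson and Kasparov \cite{HK}. We therefore obtain:

\begin{theorem}\label{TF_TH}
If $G$ is a torsion-free group, then $KG$ is semiprimitive for every field $K$ of characteristic zero. In particular, $J(\Q G)=0$.
\end{theorem}

We do not settle the problem for all groups with torsion. Theorem~\ref{MAIN} shows that if a counterexample exists, then there is a finitely generated amenable one.

The two counting arguments are given in Section~\ref{PG}. In the first, free generators are replaced by group elements with matrix coefficients in general position. This device is due to Bartholdi \cite{Ba}, and our choice of coefficients follows the pattern of expander codes \cite{SS}. The second is in the spirit of the intersection theorems of Zalesskii and Passman for normal subgroups (see \cite[Chapter 9]{Ps77}). In Section~\ref{PF}, we join the two by means of a criterion of Breuillard, Kalantar, Kennedy and Ozawa \cite{BKKO}, and prove Theorem~\ref{MAIN}. Theorem~\ref{TF_TH} is proved in Section~\ref{TF}, and groups with torsion are treated in Section~\ref{WT}.

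We write $\N$ for the set of positive integers and $[n]$ for $\{1,\ldots,n\}$. If $X\subseteq G$, then $KX$ is the $K$-span of $X$ in $KG$, and $\Supp(\alpha)$ is the support of $\alpha\in KG$. Ideals are two-sided unless we say otherwise. The amenable radical of a group is its largest amenable normal subgroup. Subgroups, quotients and extensions of amenable groups are amenable. We use F{\o}lner's condition in the following form: if $T$ is a finite subset of an amenable group $H$, then $|T\Phi|\leq2|\Phi|$ for some non-empty finite set $\Phi\subseteq H$.

\section{Product graphs}\label{PG}

This section contains two results on the conjugates of an element of an ideal. The first combines them into a matrix which enlarges supports, and the second uses them to remove part of the element. The graphs we need are the following.

\begin{definition}
Let $\mathbf{s}=(s_1,\ldots,s_d)$ be a sequence in a group $\Gamma$, and let $\Omega$ be a finite subset of $\Gamma$. The \emph{product graph} $\mathcal{P}(\mathbf{s},\Omega)$ is the bipartite multigraph with left vertex set $\Omega$, right vertex set $\Gamma$ and edge set $[d]\times\Omega$, in which the edge $(j,x)$ joins $x$ to $s_jx$. We write $\deg(y)$ for the degree of the right vertex $y$.
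\end{definition}

\begin{definition}
Let $\eps>0$. We call $\mathbf{s}$ \emph{$\eps$-thin} if, for every finite set $\Omega\subseteq\Gamma$, the graph $\mathcal{P}(\mathbf{s},\Omega)$ satisfies
$$\sum_{y\in\Gamma}\deg(y)^2\leq\eps^2d^2|\Omega|.$$
\end{definition}

The function $\deg$ is the image of the indicator function of $\Omega$ under $\sum_j\lambda(s_j)$. Hence the sequences $(t_ift_i^{-1})_{i\in[n]}$ in $(\dagger)$ are $\eps$-thin. Note also that an $\eps$-thin sequence remains $\eps$-thin if all of its terms are repeated the same number of times.

Let $\pi:M\to\Gamma$ be a surjective group homomorphism. By a \emph{graded $KM$-module} we mean a left $KM$-module $W$ with a vector space decomposition $W=\bigoplus_{x\in\Gamma}W_x$ such that $gW_x=W_{\pi(g)x}$ for all $g\in M$ and $x\in\Gamma$. A column $w\in W^k$ has components $w_x\in W_x^k$, and we put $\Supp(w):=\{x\in\Gamma\mid w_x\neq0\}$. This is a finite set.

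\begin{theorem}\label{EXP}
Let $K$ be an infinite field, and let $\pi:M\to\Gamma$ be a homomorphism onto a non-trivial group satisfying $(\dagger)$. Let $W$ be a graded $KM$-module, and let $a$ be a $K$-linear operator on $W$. Suppose that there is a finite set $F\subseteq\Gamma\setminus\{1\}$ such that
$$(a-1)W_x\subseteq\sum_{f\in F}W_{fx}\quad\text{for all }x\in\Gamma.$$
Then there are $r\in\N$ and an $r\times r$ matrix $Y$, whose entries are $K$-linear combinations of operators $gah$ with $g,h\in M$, such that
$$|\Supp(Yw)|\geq3\,|\Supp(w)|\quad\text{for all }w\in W^r.$$
\end{theorem}

The proof rests on two lemmas, one for each of the two steps described in the introduction.

\begin{lemma}\label{L1}
Let $F$ be a non-empty finite subset of $\Gamma$, and let $t_1,\ldots,t_n\in\Gamma$. Suppose that $(t_ift_i^{-1})_{i\in[n]}$ is $\eps$-thin for each $f\in F$, where $\eps=1/(2|F|)$. Then for each finite set $\Omega\subseteq\Gamma$, there is $i\in[n]$ with
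$$|\Omega\setminus t_iFt_i^{-1}\Omega|\geq|\Omega|/2.$$
\end{lemma}

\begin{proof}
Fix $f\in F$, and consider the product graph of $(t_ift_i^{-1})_{i\in[n]}$ and $\Omega$. By the Cauchy--Schwarz inequality,
$$\sum_{i=1}^n|\Omega\cap t_ift_i^{-1}\Omega|=\sum_{y\in\Omega}\deg(y)\leq\eps n|\Omega|.$$
Summing over $f$ gives $\sum_i|\Omega\cap t_iFt_i^{-1}\Omega|\leq n|\Omega|/2$, and so some term of this sum is at most $|\Omega|/2$.
\end{proof}

\begin{lemma}\label{L2}
Let $\mathbf{s}=(s_1,\ldots,s_d)$ be $\eps$-thin, and let $r\geq4\eps^2d$. Let $\mathcal{E}$ be a set of at least $d|\Omega|/2$ edges of $\mathcal{P}(\mathbf{s},\Omega)$, and let $m(y)$ be the number of edges in $\mathcal{E}$ at the right vertex $y$. Then the set $B:=\{y\in\Gamma\mid1\leq m(y)\leq r\}$ satisfies $|B|\geq|\Omega|/(16\eps^2)$.
\end{lemma}

\begin{proof}
We may assume that $\Omega\neq\emptyset$. Since $m(y)\leq\deg(y)$, we have $\sum_ym(y)^2\leq\eps^2d^2|\Omega|$. Hence
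$$\sum_{m(y)>r}m(y)\leq\frac{\eps^2d^2|\Omega|}{r}\leq\frac{d|\Omega|}{4},$$
and so $\sum_{y\in B}m(y)\geq d|\Omega|/4$. The Cauchy--Schwarz inequality now gives $(d|\Omega|/4)^2\leq|B|\,\eps^2d^2|\Omega|$, which is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{EXP}]
Since $\Gamma\neq1$, we may assume that $F\neq\emptyset$. For $t\in\Gamma$, let $\hat t\in M$ be a preimage of $t$. By $(\dagger)$, there are $t_1,\ldots,t_n$ as in Lemma~\ref{L1}. Put $a_i:=\hat t_i\,a\,\hat t_i^{-1}$, and let $C$ be the $nr\times r$ matrix obtained by stacking the scalar matrices $a_1I_r,\ldots,a_nI_r$, where $r$ will be chosen below.

If $w\in W^r$ has support $\Omega$, then $(a_i-1)w$ is supported in $t_iFt_i^{-1}\Omega$. Thus $(a_iw)_x=w_x\neq0$ for every $x\in\Omega\setminus t_iFt_i^{-1}\Omega$. By Lemma~\ref{L1}, for any value of $r$,
\begin{equation}\label{E1}
|\Supp(Cw)|\geq\tfrac12|\Supp(w)|\quad\text{for all }w\in W^r.
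\end{equation}

Now let $\eps:=(96n)^{-1/2}$. Applying $(\dagger)$ to a single non-identity element, we obtain an $\eps$-thin sequence $\mathbf{s}=(s_1,\ldots,s_d)$. After repeating each term $2n$ times, we may write $d=2nr$ with $r\in\N$. Then $r\geq4\eps^2d$. Choose distinct $c_1,\ldots,c_d\in K$, and define a row $\varphi_j$ and a column $\psi_j$ by
$$\varphi_j:=(1,c_j,\ldots,c_j^{nr-1}),\qquad\psi_j:=(1,c_j,\ldots,c_j^{r-1})^{T}.$$
By the Vandermonde determinant, any $nr$ of the $\varphi_j$ are linearly independent, and so are any $r$ of the $\psi_j$. Consider the $r\times nr$ matrix
$$Q:=\sum_{j=1}^d\psi_j\,\hat s_j\,\varphi_j$$
over $KM$.

Let $v\in W^{nr}$ have support $\Omega$, and let $\mathcal{E}$ be the set of edges $(j,x)$ of $\mathcal{P}(\mathbf{s},\Omega)$ such that $\varphi_jv_x\neq0$. For each $x\in\Omega$, we have $\varphi_jv_x=0$ for fewer than $nr=d/2$ indices $j$. Hence $|\mathcal{E}|\geq d|\Omega|/2$. For $y\in\Gamma$,
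$$(Qv)_y=\sum_{(j,x)\in\mathcal{E},\ s_jx=y}\psi_j\,(\hat s_j\varphi_jv_x).$$
In this sum, each $\hat s_j\varphi_jv_x$ is a non-zero vector in $W_y$, and different terms have different indices $j$. If the number of terms is between $1$ and $r$, then the columns $\psi_j$ which occur are linearly independent, and so $(Qv)_y\neq0$. By Lemma~\ref{L2},
\begin{equation}\label{E2}
|\Supp(Qv)|\geq\frac{|\Supp(v)|}{16\eps^2}\geq6\,|\Supp(v)|.
\end{equation}
By (\ref{E1}) and (\ref{E2}), the matrix $Y:=QC$ has the desired properties.
\end{proof}

We turn to conjugation by elements of an amenable subgroup. Here products can be made to coincide very often, and we use the coincidences to produce a linear dependence.

\begin{theorem}\label{INT}
Let $K$ be a field, $I$ an ideal of $KG$, and $H_1\subseteq H$ amenable subgroups of $G$. Let $\alpha=\alpha_0+\alpha_1\in I$, where $\alpha_0\neq0$ commutes with every element of $H_1$. Suppose that each $x\in\Supp(\alpha_1)$ satisfies
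$$x^{-1}H_1x\subseteq H\quad\text{and}\quad[H_1:C_{H_1}(x)]=\infty.$$
Then there is $\beta\in KH$ such that $0\neq\alpha_0\beta\in I$.
\end{theorem}

We first isolate the combinatorial part of the argument.

\begin{lemma}\label{L3}
Let $H$ be an amenable subgroup of $G$, and let $X$ be a non-empty finite subset of $G$. Let $X_i$, for $i\in\N$, be pairwise disjoint subsets of $XH$, each with $|X|$ elements. Then for every $\eta>0$, there are a non-empty finite set $\Phi\subseteq H$ and a finite set $V\subseteq G$ such that
$$|V|+|\Phi'|<\eta|\Phi|,\quad\text{where }\Phi':=\{h\in\Phi\mid X_ih\not\subseteq V\text{ for all }i\in\N\}.$$
\end{lemma}

\begin{proof}
Let $k:=|X|$. Choose $\delta\in(0,1)$ with $2k\delta<\eta/2$, and then $n\in\N$ with $(1-\delta^k)^n<\eta/2$. There is a finite set $T\subseteq H$ such that $X_i\subseteq XT$ for all $i\in[n]$. Choose a non-empty finite set $\Phi\subseteq H$ with $|T\Phi|\leq2|\Phi|$, so that $|XT\Phi|\leq2k|\Phi|$.

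Form a random set $V$ by including each element of $XT\Phi$ independently with probability $\delta$. For $h\in\Phi$, the sets $X_1h,\ldots,X_nh$ are disjoint $k$-element subsets of $XT\Phi$. Thus $h\in\Phi'$ with probability at most $(1-\delta^k)^n$. The expected value of $|V|+|\Phi'|$ is therefore at most
$$2k\delta|\Phi|+(1-\delta^k)^n|\Phi|<\eta|\Phi|,$$
and some choice of $V$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{INT}]
If $\alpha_1=0$, take $\beta=1$. Otherwise, let $X:=\Supp(\alpha_1)$ and $S:=\Supp(\alpha_0)$.

We choose $h_1,h_2,\ldots\in H_1$ so that the sets $X_i:=h_iXh_i^{-1}$ are pairwise disjoint. Suppose that $h_1,\ldots,h_{i-1}$ have been chosen. The elements $h\in H_1$ for which $hXh^{-1}$ meets $X_1\cup\cdots\cup X_{i-1}$ lie in finitely many cosets of the subgroups $C_{H_1}(x)$, $x\in X$. By B.~H.~Neumann's lemma \cite{Ne}, a group is not the union of finitely many cosets of subgroups of infinite index, and so $h_i$ can be chosen. Moreover, $X_i\subseteq XH$, because
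$$h_ixh_i^{-1}=x\,(x^{-1}h_ix)\,h_i^{-1}\in xH\quad\text{for }x\in X.$$
Let $\Phi$, $V$ and $\Phi'$ be given by Lemma~\ref{L3} with $\eta:=|S|^{-2}$.

If $h\in\Phi\setminus\Phi'$, then $X_ih\subseteq V$ for some $i$. As $h_i$ commutes with $\alpha_0$, we have
$$\alpha_0h=h_i\alpha h_i^{-1}h-h_i\alpha_1h_i^{-1}h\in I+KV.$$
Hence the image of the space $\alpha_0K\Phi$ in $KG/I$ has dimension at most $|V|+|\Phi'|$, which is less than $|\Phi|/|S|^2$.

On the other hand, let $\Psi\subseteq\Phi$ be maximal such that the sets $Sh$, $h\in\Psi$, are pairwise disjoint. Then $\Phi\subseteq S^{-1}S\Psi$, and the elements $\alpha_0h$, $h\in\Psi$, are linearly independent. Thus
$$\dim\alpha_0K\Phi\geq|\Psi|\geq|\Phi|/|S|^2.$$
It follows that $\alpha_0K\Phi\cap I\neq0$.
\end{proof}

\section{Proof of Theorem~\ref{MAIN}}\label{PF}

Three lemmas precede the proof. The first collects classical facts due to Amitsur, Villamayor and Passman, and the second collects the results on $C^*$-simplicity which we use. The third is an application of Theorem~\ref{EXP}.

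\begin{lemma}[{see \cite[Chapters 4 and 7]{Ps77}}]\label{STD}
Let $K$ be a field, $G$ a group, and $H$ a subgroup of $G$.
\begin{enumerate}[(1)]
\item $J(KG)\cap KH\subseteq J(KH)$. In particular, $KG$ is semiprimitive if every finite subset of $G$ lies in a subgroup whose group algebra is semiprimitive.
\item If $H$ is normal of finite index $n$, then $J(KG)^n\subseteq J(KH)KG$. If, in addition, $n\neq0$ in $K$, then $J(KG)=J(KH)KG$.
\item If $KG$ has a non-zero nilpotent ideal, then $K$ has characteristic $p>0$ and $G$ has a finite normal subgroup of order divisible by $p$.
\item If $K'$ is a separable algebraic extension of $K$, then $J(K'G)=K'\cdot J(KG)$.
\item If $K$ has characteristic zero and is not algebraic over $\Q$, then $KG$ is semiprimitive.
\end{enumerate}
\end{lemma}

Following \cite{BKKO}, we call a subgroup of $\Gamma$ \emph{normalish} if every intersection of finitely many of its conjugates is infinite.

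\begin{lemma}\label{CS}
Let $\Gamma$ be a group.
\begin{enumerate}[(1)]
\item {\rm(\cite{Ha}, \cite{Ke})} If $\Gamma$ is $C^*$-simple, then $\Gamma$ satisfies $(\dagger)$.
\item {\rm(\cite[Theorem 6.2]{BKKO})} If $\Gamma$ has no non-trivial finite normal subgroup and no amenable normalish subgroup, then $\Gamma$ is $C^*$-simple.
\item {\rm(\cite[Theorem 1.4]{BKKO})} If $\Gamma$ is $C^*$-simple, then so is every normal subgroup of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{CP}
Let $L=MD$, where $M$ and $D$ are subgroups of $L$ which centralize each other. If $L/D$ is $C^*$-simple and $KD$ is semiprimitive, then $KL$ is semiprimitive.
\end{lemma}

\begin{proof}
We may assume that $\Gamma:=L/D$ is non-trivial. If $K$ is finite, then Lemma~\ref{STD}(4), applied to $D$ and to $L$, allows us to replace $K$ by its algebraic closure. So we may also assume that $K$ is infinite. Let $\pi:M\to\Gamma$ be the natural surjection.

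Suppose that $0\neq\alpha\in J(KL)$. After multiplying $\alpha$ on the left by an element of $M$, we can write
$$\alpha=\sum_{f\in F}fb_f,\qquad b_f\in KD,$$
where $F$ is a finite subset of $M$ on which $\pi$ is injective, $1\in F$, and $b_1\neq0$. Since $KD$ is semiprimitive, there are an irreducible right $KD$-module $U$ and $u\in U$ with $ub_1\neq0$. Let $\Delta$ be the division ring of endomorphisms of $U$, acting on the left. There is a $\Delta$-linear map $U\to\Delta u$ which sends $ub_1$ to $u$. By the Jacobson density theorem, some $c\in KD$ agrees with this map on the finitely many vectors $ub_f$. Replacing $\alpha$ by $\alpha c$, we may assume that
$$ub_1=u\quad\text{and}\quad ub_f\in\Delta u\quad\text{for all }f\in F.$$
Hence the proper right ideal $\rho:=\{b\in KD\mid ub=0\}$ of $KD$ satisfies
\begin{equation}\label{E3}
b_1-1\in\rho\quad\text{and}\quad b_f\rho\subseteq\rho\quad\text{for all }f\in F.
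\end{equation}

Let $W:=KL/\rho KL$. For a coset $x=Dg\in\Gamma$, let $W_x$ be the image of $(KD)g$ in $W$. Since $KL$ is a free left $KD$-module on a transversal for $D$, we have $W=\bigoplus_{x\in\Gamma}W_x$ and $W_1\cong KD/\rho$. Left multiplication makes $W$ a module over the subalgebra
$$R:=\{\gamma\in KL\mid\gamma\rho KL\subseteq\rho KL\}.$$
As $M$ centralizes $D$, we have $M\subseteq R$, and $W$ is a graded $KM$-module. By (\ref{E3}), each $b_f$ lies in $R$, and $b_1$ acts on $W$ as the identity. Also, $b_fW_x\subseteq W_x$. Thus $\alpha\in R$, and
$$(\alpha-1)W_x\subseteq\sum_{f\in F\setminus\{1\}}W_{\pi(f)x}\quad\text{for all }x\in\Gamma.$$

By Lemma~\ref{CS}(1) and Theorem~\ref{EXP}, there is an $r\times r$ matrix $Y$ with entries in $R\cap J(KL)$ such that $|\Supp(Yw)|\geq3|\Supp(w)|$ for all $w\in W^r$. Since its entries lie in $J(KL)$, the matrix $Y$ lies in the radical of the full matrix ring over $KL$. So there is a column $q\in(KL)^r$ with
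$$(1-Y)q=(1,0,\ldots,0)^T.$$
Let $w$ be the image of $q$ in $W^r$. Since $1\notin\rho$, we have $\Supp(w-Yw)=\{1\}$. In particular, $w\neq0$, and therefore
$$1=|\Supp(w-Yw)|\geq|\Supp(Yw)|-|\Supp(w)|\geq2|\Supp(w)|\geq2,$$
a contradiction.
\end{proof}

We now use Theorem~\ref{INT} to bring an arbitrary group into the situation of Lemma~\ref{CP}.

\begin{proof}[Proof of Theorem~\ref{MAIN}]
By Lemma~\ref{STD}(1), $KA$ is semiprimitive for every amenable subgroup $A$ of $G$. In particular, if $K$ has characteristic $p>0$, then $G$ has no element of order $p$. Suppose that $J:=J(KG)\neq0$.

Call a pair $(F,D)$ \emph{admissible} if $F$ is a finite subset of $G$, $D$ is an amenable subgroup of $G$ which centralizes $F$, and $J$ has a non-zero element supported in $FD$. Admissible pairs exist, as we may take $D=1$. Fix one with $|F|$ as small as possible. Multiplying on the left by the inverse of an element of $F$, we may assume that $1\in F$. Let
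$$0\neq\alpha=\sum_{f\in F}fb_f\in J,\qquad b_f\in KD.$$
By minimality, the cosets $fD$ are distinct and every $b_f$ is non-zero. Let $P:=\langle F\rangle$, and let $Z$ be the center of $P$. Note that $D$ centralizes $P$.

\begin{claim}\label{C1}
Let $A$ be an amenable subgroup of $P$. Then some intersection of finitely many conjugates of $A$ in $P$ has a subgroup of finite index which lies in $Z$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{C1}]
Let $\mathcal{D}$ be the set of subgroups of $P$ which have finite index in the intersection of some non-empty finite family of conjugates of $A$ in $P$. The members of $\mathcal{D}$ are amenable, and $\mathcal{D}$ is closed under conjugation in $P$, under finite intersections, and under passing to subgroups of finite index.

Let $F_0$ be the set of those $f\in F$ which centralize some member of $\mathcal{D}$. Then $1\in F_0$, and there is a single $H\in\mathcal{D}$ which centralizes all of $F_0$. Put
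$$H_1:=\bigcap_{f\in F}fHf^{-1},\qquad\alpha_0:=\sum_{f\in F_0}fb_f,\qquad\alpha_1:=\alpha-\alpha_0.$$
Then $H_1\in\mathcal{D}$ and $H_1\subseteq H$. The element $\alpha_0$ is non-zero and commutes with every element of $H$.

Let $x\in\Supp(\alpha_1)$, say $x\in fD$ with $f\in F\setminus F_0$. Since $D$ centralizes $P$, we have
$$x^{-1}H_1x=f^{-1}H_1f\subseteq H\quad\text{and}\quad C_{H_1}(x)=C_{H_1}(f).$$
If $C_{H_1}(f)$ had finite index in $H_1$, then it would belong to $\mathcal{D}$, and $f$ would belong to $F_0$. So this index is infinite.

By Theorem~\ref{INT}, there is $\beta\in KH$ with $0\neq\alpha_0\beta\in J$. This element is supported in $F_0DH$. The group $DH$ is a quotient of $D\times H$, so it is amenable, and it centralizes $F_0$. Thus $(F_0,DH)$ is admissible, and $F_0=F$ by minimality. Hence $H\subseteq Z$, as required.
\end{proof}

Let $N$ be the amenable radical of $P$, so that $Z\subseteq N$, and let $M:=C_P(N)$.

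\begin{claim}\label{C2}
The group $P/N$ is $C^*$-simple, and $M$ is a normal subgroup of finite index in $P$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{C2}]
By the definition of $N$, the group $P/N$ has no non-trivial finite normal subgroup. Every amenable subgroup of $P/N$ has the form $A/N$ with $A$ amenable. By Claim~\ref{C1}, some intersection of finitely many conjugates of $A/N$ is finite. Hence $P/N$ is $C^*$-simple by Lemma~\ref{CS}(2).

Clearly $M$ is normal in $P$. By Claim~\ref{C1} with $A=N$, the index $k:=[N:Z]$ is finite. Let $P_1$ be the kernel of the conjugation action of $P$ on $N/Z$. It has finite index in $P$, and so it is finitely generated. Fix $g\in N$. For $x\in P_1$, the commutator $[x,g]$ lies in $Z$. Hence $x\mapsto[x,g]$ is a homomorphism $P_1\to Z$, and $[x,g]^k=[x,g^k]=1$. Its image is a finitely generated abelian group of finite exponent, and is therefore finite. Thus $C_P(g)$ has finite index in $P$. Since $M$ is the intersection of the groups $C_P(g)$, as $g$ runs over a transversal for $Z$ in $N$, it has finite index as well.
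\end{proof}

Let $D':=(M\cap N)D$ and $L:=MD=MD'$. The group $D'$ is amenable, so $KD'$ is semiprimitive. Both $M\cap N$ and $D$ centralize $M$, and hence so does $D'$. Since $M\cap D\subseteq Z\subseteq N$, we have
$$M\cap D'=(M\cap N)(M\cap D)=M\cap N.$$
It follows that $L/D'\cong M/(M\cap N)\cong MN/N$. This is a normal subgroup of $P/N$, so it is $C^*$-simple by Claim~\ref{C2} and Lemma~\ref{CS}(3). By Lemma~\ref{CP}, $KL$ is semiprimitive.

Finally, $L$ is a normal subgroup of finite index in $L_1:=PD$. By Lemma~\ref{STD}(2), the ideal $J(KL_1)$ is nilpotent. Since $G$ has no element of order $p$ when $K$ has characteristic $p>0$, Lemma~\ref{STD}(3) gives $J(KL_1)=0$. But $0\neq\alpha\in J\cap KL_1\subseteq J(KL_1)$ by Lemma~\ref{STD}(1). This contradiction proves the theorem.
\end{proof}

\section{Semiprimitivity of group algebras of torsion-free groups}\label{TF}

In view of Theorem~\ref{MAIN}, only amenable groups remain to be considered. Higson and Kasparov \cite{HK} proved the Baum--Connes conjecture for a class of groups which contains all countable amenable groups. For a torsion-free group, surjectivity of the Baum--Connes assembly map implies the Kadison--Kaplansky conjecture (see \cite{Va}). We use these results in the following form.

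\begin{lemma}[\cite{HK}, \cite{Va}]\label{KK}
If $A$ is a countable torsion-free amenable group, then $0$ and $1$ are the only projections in $C^*_r(A)$.
\end{lemma}

The next observation is elementary, and we claim no novelty for it.

\begin{lemma}\label{SP}
Let $A$ be a group such that $0$ and $1$ are the only projections in $C^*_r(A)$. Then $\Q A$ is semiprimitive.
\end{lemma}

\begin{proof}
Suppose that $0\neq\alpha=\sum_gc_gg\in J(\Q A)$. Let $\alpha^*:=\sum_gc_gg^{-1}$ and $\beta:=\alpha^*\alpha\in J(\Q A)$. The operator $\lambda(\beta)$ is self-adjoint. Its spectrum is connected, since otherwise the continuous functional calculus would give a projection in $C^*_r(A)$ other than $0$ and $1$. So the spectrum is the closed interval whose end points are the infimum and the supremum of $\langle\lambda(\beta)\xi,\xi\rangle$ over unit vectors $\xi\in\ell^2(A)$. Taking for $\xi$ the indicator function of the identity, we see that the spectrum contains the positive rational number
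$$q:=\sum_gc_g^2.$$
However, $q-\beta=q(1-q^{-1}\beta)$ is invertible in $\Q A$, because $q^{-1}\beta\in J(\Q A)$. Thus $q-\lambda(\beta)$ is invertible, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TF_TH}]
Every finitely generated amenable subgroup $A$ of $G$ is countable and torsion-free, so $\Q A$ is semiprimitive by Lemmas~\ref{KK} and~\ref{SP}. By Theorem~\ref{MAIN}, $\Q G$ is semiprimitive. If $K$ is algebraic over $\Q$, then $KG$ is semiprimitive by Lemma~\ref{STD}(4), and otherwise it is semiprimitive by Lemma~\ref{STD}(5).
\end{proof}

A group is \emph{residually virtually torsion-free} if its normal subgroups with virtually torsion-free quotient have trivial intersection. This class contains both the torsion-free groups and the residually finite groups.

\begin{corollary}\label{RV}
If $G$ is residually virtually torsion-free, then $KG$ is semiprimitive for every field $K$ of characteristic zero.
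\end{corollary}

\begin{proof}
For virtually torsion-free groups, this follows from Theorem~\ref{TF_TH} and Lemma~\ref{STD}(2). In general, let $0\neq\alpha\in KG$. The class of virtually torsion-free groups is closed under subgroups and finite direct products, so $G$ has a virtually torsion-free quotient $\overline G$ into which $\Supp(\alpha)$ maps injectively. The image of $\alpha$ in $K\overline G$ is non-zero, while $J(KG)$ maps into $J(K\overline G)=0$. Hence $\alpha\notin J(KG)$.
\end{proof}

\section{Groups with torsion}\label{WT}

Theorem~\ref{MAIN} places no restriction on the field, and it allows torsion. Thus each semiprimitivity theorem for a class of amenable groups extends to all groups whose finitely generated amenable subgroups lie in that class. We record two cases.

\begin{theorem}\label{WT_TH}
The group algebra $KG$ is semiprimitive in each of the following cases.
\begin{enumerate}[(1)]
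\item $K$ has characteristic zero, and each finitely generated amenable subgroup of $G$ is elementary amenable or residually virtually torsion-free.
\item $K$ has characteristic $p>0$, $G$ has no element of order $p$, and each finitely generated amenable subgroup of $G$ is elementary amenable.
\end{enumerate}
\end{theorem}

For elementary amenable groups themselves, the conclusion is a consequence of the classical extension theorems. We give the short deduction.

\begin{lemma}\label{EA}
Let $A$ be an elementary amenable group. If $K$ has characteristic $p>0$, assume that $A$ has no element of order $p$. Then $KA$ is semiprimitive.
\end{lemma}

\begin{proof}
Let $N\subseteq H$ be subgroups of $A$ such that $N$ is normal in $H$ and $KN$ is semiprimitive. If $H/N$ is finite, then $KH$ is semiprimitive by Lemma~\ref{STD}(2) and (3).

The same is true if $H/N$ is infinite cyclic. Indeed, otherwise there is $\alpha\in J(KH)$ with $1\in\Supp(\alpha)$. For a prime $\ell$, let $H_\ell$ be the subgroup of index $\ell$ in $H$ which contains $N$. Choose $\ell$ so large that $\ell\neq0$ in $K$ and $\Supp(\alpha)\cap H_\ell\subseteq N$. By Lemma~\ref{STD}(2), the part of $\alpha$ supported in $H_\ell$ lies in $J(KH_\ell)$. It is non-zero and belongs to $KN$, which contradicts Lemma~\ref{STD}(1).

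Combining these two cases, we see that $KH$ is semiprimitive whenever $H/N$ is finitely generated and virtually abelian. By \cite[Lemma 3.1]{KLM}, every elementary amenable group is obtained from the trivial group by transfinite iteration of two operations. The first passes to a group in which each finite subset lies in a subgroup already obtained, and the second forms an extension with finitely generated virtually abelian quotient. The lemma now follows from Lemma~\ref{STD}(1) by transfinite induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{WT_TH}]
By Corollary~\ref{RV} and Lemma~\ref{EA}, the hypothesis of Theorem~\ref{MAIN} holds in both cases.
\end{proof}

What remains of the semiprimitivity problem in characteristic zero is therefore the case of finitely generated amenable groups which are neither elementary amenable nor residually virtually torsion-free.

\end{document}
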